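# Exclusion dynamics decorrelate critical percolation as fast as independent resampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let critical planar percolation evolve by an exclusion process. We show that for every symmetric jump kernel, crossing events decorrelate on the same time scale as under independent resampling. This answers the nearest-neighbour question of Broman, Garban and Steif. We also show that for every doubly stochastic kernel with zero diagonal, symmetric or not, there are exceptional times with an infinite cluster. On the triangular lattice these times have Hausdorff dimension 31/36. This proves the Garban–Vanneuville conjecture on the triangular lattice. On the square lattice it proves existence and expresses the dimension in terms of static arm probabilities.

## 1. Introduction

We consider site percolation on the triangular lattice $\mathbb T$ and bond percolation on $\mathbb Z^2$. The sites, respectively edges, are called *bits*, and $\mathcal I$ is the set of bits. The critical measure $\mu$ is the uniform product measure on $\{0,1\}^{\mathcal I}$, where 1 means open.

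A *kernel* is a doubly stochastic matrix $K$ on $\mathcal I$ with zero diagonal. We assume neither translation invariance nor irreducibility. The $K$-exclusion process $(\omega_t)$ has generator
$$\mathcal L u(\omega)=\sum_{x,y}K(x,y)\,\omega(x)(1-\omega(y))\,\bigl(u(\tau_{xy}\omega)-u(\omega)\bigr),$$
where $\tau_{xy}$ exchanges the values at $x$ and $y$. We start the process from $\mu$, which is invariant [Li]. If $K$ is symmetric, each pair $b=\{x,y\}$ exchanges its values at rate $K(b)=K(x,y)$. A time $t$ is *exceptional* if $\omega_t$ has an infinite open cluster.

### Previous results

For independent resampling, Benjamini, Kalai and Schramm [BKS] proved that crossings are noise sensitive. Schramm and Steif [SS] found exceptional times on $\mathbb T$. Garban, Pete and Schramm [GPS] obtained the sharp decorrelation time, the dimension $31/36$ on $\mathbb T$, and exceptional times on $\mathbb Z^2$. Tassion and Vanneuville [TV] gave a proof by differential inequalities.

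For exclusion dynamics, the known results require long jumps.

- Broman, Garban and Steif [BGS] proved that crossings at scale $n$ decorrelate when the jumps have range $n^a$ for some $a>0$. They left the nearest-neighbour case open.
- Garban and Vanneuville [GV] found exceptional times for $K(x,y)\propto|x-y|^{-2-a}$ when $a$ is small. On $\mathbb T$ they cover $a<217/816$, with dimension between $1-\frac5{36}(1-\frac{68}{21}a)^{-1}$ and $31/36$. They determined the dimension exactly only for kernels with logarithmic tails.

Conjecture 1.7 of [GV] (arXiv numbering) states that for *every* symmetric kernel, exceptional times exist and have dimension $31/36$. To our knowledge, neither exceptional times nor qualitative noise sensitivity were known for any kernel of bounded range.

### New results

Let $g_n$ be the indicator of an open left–right crossing of $[0,n]^2$. Let $f_R$ be the indicator that the origin is connected to distance $R$, using graph distance on $\mathbb T$ and $\ell^\infty$ distance on $\mathbb Z^2$. Put $\alpha_1(R)=\mathbb E f_R$, let $\alpha_4(R)$ be the alternating four-arm probability, and set
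$$\Lambda(R)=R^2\alpha_4(R),\qquad \theta=\limsup_{R\to\infty}\frac{\log(1/\alpha_1(R))}{\log\Lambda(R)}.$$
Known estimates, recalled in Section 5, give $\theta<1$ on both lattices and $\theta=5/36$ on $\mathbb T$.

**Theorem 1.** *On either lattice and for every kernel $K$, the set of exceptional times almost surely has Hausdorff dimension $1-\theta>0$. On $\mathbb T$ this dimension is $31/36$.*

This covers nearest-neighbour exclusion. It also covers asymmetric processes, which lie outside the conjecture. On $\mathbb Z^2$, the value $31/36$ follows from the static arm exponents $5/48$ and $5/4$, which we neither prove nor assume.

To state the correlation estimates, write $C_K(f,t)=\mathbb E[f(\omega_0)f(\omega_t)]$. For $h:\mathcal I\to[0,\infty)$, put $h(S)=\sum_{x\in S}h(x)$ and
$$Q(f,h)=\sum_S\hat f(S)^2e^{-h(S)},$$
where $\hat f(S)$ are the Fourier–Walsh coefficients. Equivalently, $Q(f,h)=\mathbb E[f(\omega)f(\omega')]$, where $\omega'$ resamples each bit $x$ of $\omega$ independently with probability $1-e^{-h(x)}$. For constant $h=t$, this is the correlation at time $t$ under independent resampling.

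**Theorem 2.** *There are absolute constants $c,C>0$ such that for every symmetric kernel $K$ and every $t\in[0,1]$,*
$$Q(g_n,2t)\le C_K(g_n,t)\le Q(g_n,ct)+Cn^{-c},\tag{1}$$
$$Q(f_{2R},2t)\le C_K(f_{2R},t)\le C\,Q(f_R,ct).\tag{2}$$
*Consequently, for any symmetric kernels $K_n$ and times $t_n$:*

- *if $t_n\Lambda(n)\to\infty$, then $\operatorname{Cov}(g_n(\omega_0),g_n(\omega_{t_n}))\to0$;*
- *if $t_n\Lambda(n)\to0$, then $\mathbb P(g_n(\omega_0)\ne g_n(\omega_{t_n}))\to0$.*

On $\mathbb T$ the decorrelation time is therefore $n^{-3/4+o(1)}$, whatever the symmetric kernel.

### The comparison theorem

Both theorems follow from one inequality. On $\mathbb T$, let $B_r(x)$ be the ball of radius $r$ in graph distance. On $\mathbb Z^2$, call the left or lower endpoint of an edge its *base point*. There the distance between two edges is the $\ell^\infty$ distance between their base points, and $B_r(x)$ is the corresponding ball of edges.

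A *connection function* is the indicator $f$ that two vertex sets $A,Z$ are joined by a path of open bits in a given finite set $G\subset\mathcal I$. A bit $x$ is *interior* if $B_{22}(x)\subset G$ and no bit of $B_{22}(x)$ lies in $A\cup Z$ (on $\mathbb T$) or has an endpoint in $A\cup Z$ (on $\mathbb Z^2$). A bit is *regular* if it is interior or lies outside $G$. Define
$$\kappa(x)=\mathbf 1\{x\text{ regular}\}\sum_{y\text{ regular}}K(x,y).$$

**Theorem 3.** *There is an absolute constant $c_1\in(0,1)$ such that for every connection function $f$, symmetric kernel $K$ and $t\in[0,1]$,*
$$Q(f,2t)\le C_K(f,t)\le Q(f,c_1t\kappa).$$

The lower bound is elementary. The upper bound is the main point.

### Method

The papers [BGS, GV] follow the Fourier spectral sample under the dynamics. This is difficult because Walsh functions are not eigenfunctions of the exclusion semigroup.

We use instead the semigroup viewpoint from which Bouyrie [Bo], building on [CL], proved quantitative noise sensitivity without an eigenbasis. The two arguments are similar in outline. One differentiates the stability along the semigroup and splits the derivative into directions that commute with the semigroup. A cut-off in each direction then reduces an $L^2$ estimate to an $L^1$ estimate, which can be passed through the semigroup.

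Two differences arise here. Exchanges do not commute, so we first reduce to exchanges along a random matching. We also need a lower bound on each directional term. Our cut-off therefore selects local patterns on which the derivative has a known sign, and a local modification argument replaces hypercontractivity. Comparing two derivatives by local modification is an idea of Aizenman and Grimmett [AG]. Its combinatorics needs care [BBR], so we give that part in full.

## 2. Local geometry

Fix a connection function $f$. A set of bits is *pivotal* in $\omega$ if closing all of it gives $f=0$ and opening all of it gives $f=1$.

For distinct bits $x,y$, say that $y$ is a *dead end relative to $x$* if:

- on $\mathbb T$, all neighbours of $y$ other than $x$ are closed;
- on $\mathbb Z^2$, the edge $y$ has an endpoint, not on $x$, at which all other edges are closed.

An interior dead end lies on no simple open path from $A$ to $Z$. It is therefore not pivotal, whatever the states of $x$ and $y$.

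**Lemma 4.** *Let $x$ be interior, let $1\le m\le12$, and let $y\in B_m(x)\setminus\{x\}$. Suppose $B_m(x)$ is pivotal in $\omega$. Then one can change $\omega$ inside $B_{m+10}(x)$ so that $x$ is pivotal and $y$ is a dead end relative to $x$.*

*Proof on $\mathbb Z^2$.* Let $o$ be the base point of $x$, and let $W=o+[-m-3,m+3]^2$. Open $B_m(x)$ and choose a simple open path from $A$ to $Z$ in $G$. Let $u,v$ be its first and last vertices in $W$. The path must use an edge of $B_m(x)$, so $u\ne v$.

Close every edge with an endpoint in $W$, except the edge by which the path arrives at $u$ and the edge by which it leaves $v$. By monotonicity, now $f=0$. Also $u$ is connected to $A$, $v$ is connected to $Z$, and all other vertices of $W$ are isolated.

Choose an endpoint $w$ of $y$ that is not on $x$. It has distance at least 2 from the boundary of $W$. The grid graph $W\setminus\{w\}$ is 2-connected, since all its faces are bounded by cycles. By Menger's theorem it contains two vertex-disjoint paths joining $\{u,v\}$ to the two endpoints of $x$. Open these paths. Then still $f=0$, opening $x$ gives $f=1$, and all edges at $w$ are closed.

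*Proof on $\mathbb T$.* Let $O_k$ be the set of sites at distance $k$ from $x$. It is an induced cycle of length $6k$ with six corners. Say that we are *at level $k$* if $B_{k-1}(x)$ is closed, $f=0$, and two marked open sites $u,v\in O_k$ are connected to $A$ and $Z$ respectively. The marked sites are then distinct and non-adjacent.

Put $r=m+9$. Since $B_r(x)$ is pivotal, closing it puts us at level $r+1$. We use two moves.

*Descent from level $k+1$ to level $k$, for $k\ge6$.* Number the sites along a side of $O_{k+1}$ by $0,\dots,k+1$, and those along the corresponding side of $O_k$ by $0,\dots,k$. A non-corner site $i$ of $O_k$ has outer neighbours $i$ and $i+1$. The outer neighbours of a corner are the corresponding corner of $O_{k+1}$ and its two neighbours on that cycle.

On each side of $O_{k+1}$, choose an edge $\{j,j+1\}$ with $1\le j\le k-1$ that contains neither $u$ nor $v$. This is possible because there are at least five candidates and at most four are excluded. Contracting these six edges identifies $O_{k+1}$ with $O_k$, by $i\mapsto i$ for $i\le j$ and $i\mapsto i-1$ for $i>j$. Corners are sent to corners.

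Let $u',v'$ be the images of $u,v$. They are distinct and non-adjacent, because no contracted edge contains $u$ or $v$. The site $u'$ is adjacent to $u$, and each of its outer neighbours equals or is adjacent to $u$. The same holds for $v'$ and $v$. Opening $u'$ and $v'$ therefore merges no clusters. Mark these two sites.

*Sliding.* Suppose we have reached level $k$ by two consecutive descents. The only open sites on $O_k\cup O_{k+1}$ are then the marked sites $u,v$ and their two predecessors. Let $U\ni u$ and $V\ni v$ be disjoint arcs of $O_k$ with no edge between them.

Every neighbour on $O_k$ of the predecessor of $v$ equals or is adjacent to $v$, so it is not in $U$. The same holds with the roles reversed. Opening $U\cup V$ thus keeps $f=0$, and we may move the marks anywhere in their arcs.

Now descend twice, to level $r-1$. The longer arc between the marks contains at least three corners. Slide each mark along this arc to the first corner it meets, leaving it in place if it is already at a corner. The marks are now at distinct corners.

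Descend twice more, to level $r-3\ge7$. The marks are still at corners. By Menger's theorem for a cycle, they can be joined by disjoint arcs to any two prescribed distinct corners, in some order. Disjoint arcs that end at corners are non-adjacent, so this is a valid slide.

Let $e_0,\dots,e_5$ be the unit lattice vectors in cyclic order, labelled so that $y-x$ makes an angle of at most $30^\circ$ with $e_0$. Prescribe the corners in directions $e_2$ and $e_4$. Then open $x+je_2$ and $x+je_4$ for $1\le j\le r-4$. Neither segment is adjacent to the other segment or to the other arc, so $x$ is now pivotal.

Seen from $x$, each site of these segments makes an angle of at least $90^\circ$ with $y$. Its Euclidean distance from $y$ is thus at least $\sqrt2$. All neighbours of $y$ lie in $B_{r-4}(x)$, so those other than $x$ are closed. ∎

Let $b=\{x,y\}\subset D\subset\mathcal I$. The *pattern* of a configuration is its restriction to $D\setminus b$. A pattern *shields* $z\in b$ if $z$ is not pivotal in any configuration with that pattern. Set $d=2\cdot45^2$.

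**Lemma 5.** *For every pair $b=\{x,y\}$ of regular bits there is a set $D\supset b$ with $|D|\le d$ and the following property. If $x$ or $y$ is pivotal in $\omega$, then $\omega$ can be changed inside $D$ so that one of $x,y$ is pivotal and the pattern shields the other.*

*Proof.* A bit outside $G$ is never pivotal, so if $b\not\subset G$ we take $D=b$. Assume now that both bits are interior.

If $y\in B_{12}(x)$, take $D=B_{22}(x)$ and apply Lemma 4 with $m=12$.

Otherwise take $D=B_{11}(x)\cup B_{11}(y)$. An interior bit $z$ is not pivotal when $B_1(z)\setminus\{z\}$ is all closed, since no simple open path from $A$ to $Z$ can use it. It is also not pivotal when that set is all open, since any such path can be diverted around it.

If $x$ or $y$ is pivotal, then $f$ changes from 0 to 1 as the balls $(B_1(x),B_1(y))$ are set successively to
$$(\text{closed},\text{closed}),\qquad(\text{open},\text{closed}),\qquad(\text{open},\text{open}).$$
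At one of the two steps, one ball is pivotal and the other is monochromatic. Apply Lemma 4 with $m=1$, and any auxiliary bit, to make the centre of the pivotal ball pivotal. The centres are at distance at least 13, so the monochromatic ball is unchanged and shields its own centre. ∎

The bound on $|D|$ does not depend on the distance between $x$ and $y$. This is what allows arbitrary kernels.

## 3. The semigroup argument for a matching

Inner products and norms are those of $L^2(\mu)$. Let $E_D$ denote averaging over the bits of $D$, and let $\tau_b$ act on functions by composition. The operators
$$L_b=\tfrac12(I-\tau_b),\qquad N_x=I-E_{\{x\}}$$
are orthogonal projections. For $b=\{x,y\}$ write $N_b=N_x+N_y$. This operator commutes with $L_b$.

**Lemma 6 (cut-off).** *Let $b=\{x,y\}$ and $D$ be as in Lemma 5. Let $H$ be a Markov operator acting only on finitely many coordinates outside $D$. Then $g=Hf$ satisfies*
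$$\langle g,N_bg\rangle\le4^d\,\|L_bg\|^2.$$

*Proof.* For $z\in b$, let $s_z$ be the indicator that the pattern shields $z$. Define the signed cut-off
$$\sigma(\omega)=(\omega(x)-\omega(y))(s_y-s_x).$$
It depends only on the bits of $D$, and $|\sigma|\le1$.

Let $f_{10}$ and $f_{01}$ be the values of $f$ with $(\omega(x),\omega(y))$ set to $(1,0)$ and $(0,1)$. Then
$$L_bf=\tfrac12(\omega(x)-\omega(y))(f_{10}-f_{01}).$$
Since $f$ is increasing, $f_{10}-f_{01}$ equals $\mathbf 1\{x\text{ pivotal}\}$ when $y$ is shielded. It equals $-\mathbf 1\{y\text{ pivotal}\}$ when $x$ is shielded. Hence
$$\sigma L_bf=\tfrac12\mathbf 1\{\omega(x)\ne\omega(y)\}\bigl(s_y\mathbf 1\{x\text{ pivotal}\}+s_x\mathbf 1\{y\text{ pivotal}\}\bigr)\ge0.$$
The last bracket does not depend on $\omega(x)$ or $\omega(y)$.

If $x$ or $y$ is pivotal in $\omega$, Lemma 5 therefore gives $E_D[\sigma L_bf](\omega)\ge2^{-d}$. Since $|N_zf|=\frac12\mathbf 1\{z\text{ pivotal}\}$, we have the pointwise bound
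$$|N_zf|\le2^{d-1}E_D[\sigma L_bf],\qquad z\in b.$$

The right side is linear in $f$. The operator $H$ preserves positivity and commutes with $N_z$, $L_b$, $E_D$ and multiplication by $\sigma$. Thus
$$|N_zg|\le H|N_zf|\le2^{d-1}E_D[\sigma L_bg]\le2^{d-1}E_D|L_bg|.$$
Take $L^2$ norms, square, and sum over $z\in b$. ∎

**Proposition 7.** *Let $M$ be a finite set of disjoint pairs of regular bits. Put $L=\sum_{b\in M}L_b$, $N=\sum_{b\in M}N_b$ and $c_0=(2e)^{-2d}$. Then*
$$\langle f,e^{-L}f\rangle\le\langle f,e^{-c_0N}f\rangle.$$

*Proof.* Only finitely many bits are involved, and the operators $L_b,N_b$ for $b\in M$ all commute. For $s\in[0,1]$ let
$$T_s=\prod_{b\in M}\exp\bigl(-(1-s)L_b-c_0sN_b\bigr),\qquad\Phi(s)=\langle f,T_sf\rangle.$$
Each factor is a self-adjoint Markov operator with spectrum in $[e^{-2},1]$. We have
$$\Phi'(s)=\sum_{b\in M}\bigl(\langle L_bf,T_sL_bf\rangle-c_0\langle f,N_bT_sf\rangle\bigr).$$

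Fix $b\in M$ and take $D$ from Lemma 5. Write $T_s=T'H^2$, where $T'$ is the product of the factors whose pairs meet $D$. The operator $H$ is the product of the remaining factors with their exponents halved, so it is a Markov operator acting outside $D$.

At most $d$ pairs of $M$ meet $D$, so $e^{-2d}I\le T'\le I$. With $g=Hf$, commutation gives
$$\langle L_bf,T_sL_bf\rangle\ge e^{-2d}\|L_bg\|^2,\qquad\langle f,N_bT_sf\rangle\le\langle g,N_bg\rangle.$$
By Lemma 6, every summand of $\Phi'(s)$ is nonnegative. Hence $\Phi(0)\le\Phi(1)$. ∎

## 4. Proof of Theorem 3

**Lower bound.** The symmetric exclusion semigroup preserves the closed span of the Walsh functions of degree $k$. On that span it acts as the transition semigroup of a $k$-element set moved by the exchanges (see [BGS, Section 3]). This chain is symmetric and has total jump rate at most $k$. Its generator thus has norm at most $2k$ on $\ell^2$, so its semigroup is at least $e^{-2kt}I$. Summing over $k$ gives the bound.

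**Reduction to a random matching.** Give each pair $b$ a Poisson clock of rate $2K(b)$. At each ring, toss a fair coin to decide whether to exchange the two values. This constructs the process. Let $X_b$ be the number of rings of $b$ in $[0,t]$.

Let $F$ be the set of pairs of regular bits that meet $G$ and have $K(b)>0$. Put
$$M=\{b\in F:\ X_b=1,\text{ and }X_{b'}=0\text{ for every other pair }b'\text{ meeting }b\}.$$
This is a finite set of disjoint pairs. Let $V(M)$ be their union, and let $L,N$ be as in Proposition 7.

Condition on all clocks, and on all coins except those of the pairs in $M$. Averaging over the latter coins produces the operator
$$P=\prod_{b\in M}\tfrac12(I+\tau_b),$$
which is the orthogonal projection onto $\ker L$. The other exchanges compose to a permutation that fixes $V(M)$ pointwise. It induces a unitary operator $U$ commuting with $P$. The conditional expectation of $f(\omega_0)f(\omega_t)$ is therefore
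$$\langle f,UPf\rangle=\langle Pf,UPf\rangle\le\|Pf\|^2\le\langle f,e^{-L}f\rangle.$$
The operator $N$ multiplies the Walsh function of $S$ by $|S\cap V(M)|$. So Proposition 7 gives
$$C_K(f,t)\le\sum_{S\subset G}\hat f(S)^2\,\mathbb E\,e^{-c_0|S\cap V(M)|}.\tag{3}$$

**The size of the matching.** Fix $S\subset G$. Let $F_S$ be the set of pairs in $F$ that meet $S$, and let $Y=Y(X)=|M\cap F_S|$. Then
$$Y\le|S\cap V(M)|,\qquad\sum_{b\in F_S}K(b)\ge\tfrac12\kappa(S).$$
Put $\psi(u)=\mathbb Ee^{-uY}$ for $u\in[0,1]$.

For $b\in F_S$, let $J_b$ be the total number of rings in $[0,t]$ on pairs meeting $b$, including $b$ itself. It is Poisson with mean at most 4, and
$$\mathbb P(b\in M)\ge2e^{-4}\,tK(b).$$
Form $X^b$ from $X$ by erasing these $J_b$ rings and then placing one ring on $b$. Then $X^b$ is independent of $J_b$, and it has the law of $X$ conditioned on $b\in M$.

Erasing one ring adds at most two pairs to $M$, because the new pairs are disjoint and must meet the pair whose ring was erased. Placing the last ring adds only $b$. Hence $Y(X^b)\le Y(X)+2J_b+1$. By independence,
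$$\psi(u)\le\mathbb E\,e^{2J_b+1}\cdot\mathbb E\,e^{-uY(X^b)}\le C_0\,\mathbb E[e^{-uY}\mid b\in M],$$
where $C_0=\exp(1+4(e^2-1))$. It follows that
$$-\psi'(u)=\sum_{b\in F_S}\mathbb P(b\in M)\,\mathbb E[e^{-uY}\mid b\in M]\ge\frac{t\,\kappa(S)}{e^4C_0}\,\psi(u).$$
Since $\psi(0)=1$, we obtain $\psi(c_0)\le e^{-c_1t\kappa(S)}$ with $c_1=c_0/(e^4C_0)$. Substituting in (3) proves the theorem. ∎

## 5. Noise sensitivity

### Known inputs

The following facts hold on both lattices, with absolute constants $c,C,\eta>0$ whose values may change from line to line. By RSW, they do not depend on the shape of the ball or the boundary conventions used to define $f_R$ and $g_n$.

**(P1) Static estimates** (see [GS] and [GV, Section 2.1]). Arm probabilities are quasi-multiplicative, and for $R\ge r\ge1$,
$$\alpha_1(2R)\ge c\,\alpha_1(R),\qquad\alpha_1(R)\ge\frac cR,\qquad\frac{\Lambda(R)}{\Lambda(r)}\ge c\Bigl(\frac Rr\Bigr)^{\eta},\qquad\alpha_1(R)\Lambda(R)\ge cR^\eta.$$
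The last inequality is due to Beffara and appears in the appendix of [GPS]. Since $\Lambda(R)\le R^2$, it gives $\theta\le1-\eta/2$.

The alternating half-plane three-arm probability from scale $r$ to scale $R$ is at most $C(r/R)^2$. Moving the sides of an $n\times n$ square by at most $j\ge1$ changes its crossing indicator with probability at most $C(j/n)^\eta$.

On $\mathbb T$ we have $\alpha_1(R)=R^{-5/48+o(1)}$ and $\alpha_4(R)=R^{-5/4+o(1)}$ [LSW, SW], so $\theta=5/36$.

**(P2) Sharp sensitivity under resampling** [GPS, Corollary 1.2]. If $t_n\Lambda(n)\to\infty$, then $Q(g_n,t_n)-(\mathbb Eg_n)^2\to0$. If $t_n\Lambda(n)\to0$, then $\mathbb Eg_n-Q(g_n,t_n)\to0$.

**(P3) One-arm correlation under resampling** ([GPS]; it also follows from [TV, Theorem 1.4] and quasi-multiplicativity). Let $\ell(t)=\min\{r\ge1:\Lambda(r)\ge1/t\}$. For $0<t\le1$ and all $R$,
$$Q(f_R,t)\le C\,\alpha_1(R)^2/\alpha_1(\ell(t)).$$

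### Averaging over the boundary

An arbitrary kernel may send many bits into the boundary layer of a connection function, where Theorem 3 gains nothing. We avoid this by averaging over the position of the boundary.

**Lemma 8.** *Let $K$ be symmetric, and consider $m$ connection functions with associated functions $\kappa_1,\dots,\kappa_m$. Suppose the non-regular bits of the $j$-th function lie in $\Sigma_0\cup\Sigma_j$. Suppose also that $\Sigma_0$ is finite and that every bit belongs to at most $q$ of the sets $\Sigma_1,\dots,\Sigma_m$. Then for every $u\in L^2(\mu)$ and $t\in[0,1]$,*
$$\frac1m\sum_{j=1}^mQ(u,c_1t\kappa_j)\le e^{2|\Sigma_0|}\,Q(u,c_1t/2)+\frac{4q}{m}\|u\|^2.$$

*Proof.* Fix a finite set $S$. For $0\le j\le m$ put
$$a_j=|S\cap\Sigma_j|+\sum_{x\in S}\sum_{y\in\Sigma_j}K(x,y).$$
Then $\kappa_j(S)\ge|S|-a_0-a_j$ for $j\ge1$. Since $K$ is doubly stochastic, $a_0\le2|\Sigma_0|$ and $\sum_{j\ge1}a_j\le2q|S|$. So at most $4q$ indices $j\ge1$ have $a_j>|S|/2$. Therefore
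$$\frac1m\sum_{j=1}^me^{-c_1t\kappa_j(S)}\le e^{2|\Sigma_0|}e^{-c_1t|S|/2}+\frac{4q}m.$$
Multiply by $\hat u(S)^2$ and sum over $S$. ∎

### Proof of Theorem 2

The lower bounds in (1) and (2) are part of Theorem 3.

For the upper bound in (1), let $m=\lfloor\sqrt n\rfloor$. For $1\le j\le m$, let $g^{(j)}$ be the crossing indicator of $[-j,n+j]^2$. Its non-regular bits lie within bounded distance of the boundary of that square. Lemma 8 thus applies with $\Sigma_0=\varnothing$ and an absolute constant $q$.

By (P1), $\mathbb P(g^{(j)}\ne g_n)\le Cn^{-\eta/2}$. Replacing one of these functions by the other changes $C_K$ or $Q$ by at most twice this probability. Applying Theorem 3 to $g^{(j)}$ gives
$$C_K(g_n,t)\le Q(g_n,c_1t\kappa_j)+Cn^{-\eta/2}.$$
Averaging over $j$ and using Lemma 8 proves (1).

For (2), use the functions $f_{R+j}$ with $1\le j\le R$, which satisfy $f_{2R}\le f_{R+j}\le f_R$. Here $\Sigma_0$ is a fixed ball around the origin, and $\Sigma_j$ is a layer of bounded width at distance $R+j$. Both $C_K$ and $Q$ are monotone in a nonnegative function, being expectations of products. Hence
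$$C_K(f_{2R},t)\le C_K(f_{R+j},t)\le Q(f_{R+j},c_1t\kappa_j)\le Q(f_R,c_1t\kappa_j).$$
Averaging gives
$$C_K(f_{2R},t)\le C\,Q(f_R,c_1t/2)+C\alpha_1(R)/R.$$
By (P1), the last term is at most $C\alpha_1(R)^2\le C\,Q(f_R,c_1t/2)$. This proves (2).

For symmetric $K$ the semigroup is self-adjoint, so $C_K(f,t)$ is nonincreasing in $t$ and at least $(\mathbb Ef)^2$. The two limits follow from (1) and (P2), applied at time $\min(t_n,1)$. ∎

**Remark.** Combining (1) with the quantitative Benjamini–Kalai–Schramm inequality ([KK], [Bo, Theorem 4.1]) gives, for symmetric $K$ and $t\le1$,
$$\operatorname{Cov}(g_n(\omega_0),g_n(\omega_t))\le7\Bigl(\sum_x\mathbb P(x\text{ pivotal for }g_n)^2\Bigr)^{ct}+Cn^{-c}.$$
Small influences alone do not force such decorrelation. If $K$ is a perfect matching, a tribes function whose tribes are unions of matched pairs is constant in time. Some geometric input such as Lemma 5 is therefore necessary.

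## 6. Proof of Theorem 1

Now $K$ is any kernel. Let $\mathcal E$ be the set of exceptional times.

### Step 1. A zero–one law

Give each ordered pair $(x,y)$ a clock of rate $K(x,y)$. When it rings, a particle at $x$ moves to $y$ if $y$ is empty.

In a time interval of length $1/4$, the pairs that ring almost surely form a graph with finite components. Indeed, the expected number of self-avoiding paths of length $k$ from a given bit is at most $2^{-k}$. This constructs the process from independent clocks and initial bits.

Compare two realizations that differ in finitely many clocks and initial bits. A common ring does not increase the number of discrepancies, and any other ring increases it by at most two. At every time the two configurations therefore differ in finitely many bits, so they have the same set $\mathcal E$. By Kolmogorov's zero–one law, $\dim\mathcal E$ is almost surely constant.

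### Step 2. An energy estimate

Fix $0<\gamma<1-\theta$ and choose $\theta'\in(\theta,1-\gamma)$. Constants in Steps 2 and 3 may depend on $\gamma$ and $\theta'$. We claim that
$$\int_0^\infty t^{-\gamma}e^{-t}\,C_K(f_{2R},t)\,dt\le C\,\alpha_1(2R)^2\qquad\text{for all }R.\tag{4}$$

Suppose first that $K$ is symmetric. The definition of $\theta$ gives $1/\alpha_1(r)\le C\Lambda(r)^{\theta'}$. Since $\Lambda(r+1)\le4\Lambda(r)$, we also have $\Lambda(\ell(t))\le C/t$. Then (2), (P3) and (P1) give
$$C_K(f_{2R},t)\le C\,\alpha_1(2R)^2\,t^{-\theta'},\qquad0<t\le1.$$
For $t>1$ the left side is at most its value at $t=1$. As $\gamma+\theta'<1$, this proves (4).

For general $K$ we use the standard resolvent comparison with the symmetric part. The matrix $\bar K=(K+K^{\mathsf T})/2$ is a symmetric kernel; let $\bar{\mathcal L}$ be its generator. The continuous functions with summable single-bit oscillations form a core for both generators in $L^2(\mu)$ [Li, Theorem I.3.9 and Proposition IV.4.1]. For such a function $u$, invariance of $\mu$ gives
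$$-\langle u,\mathcal Lu\rangle=\frac14\sum_{x,y}K(x,y)\,\|\tau_{xy}u-u\|^2=-\langle u,\bar{\mathcal L}u\rangle.$$
Since $\bar{\mathcal L}$ is self-adjoint and nonpositive, it follows that for $\lambda>0$ and $f\in L^2(\mu)$,
$$2\langle f,u\rangle-\langle u,(\lambda-\mathcal L)u\rangle\le\langle f,(\lambda-\bar{\mathcal L})^{-1}f\rangle.$$
Let $u$ tend to $(\lambda-\mathcal L)^{-1}f$ in the graph norm of $\mathcal L$. The left side tends to $\langle f,(\lambda-\mathcal L)^{-1}f\rangle$, so
$$\int_0^\infty e^{-\lambda t}C_K(f,t)\,dt\le\int_0^\infty e^{-\lambda t}C_{\bar K}(f,t)\,dt.$$
Finally,
$$t^{-\gamma}e^{-t}=\frac1{\Gamma(\gamma)}\int_0^\infty s^{\gamma-1}e^{-(1+s)t}\,ds.$$
By Tonelli's theorem, (4) for $\bar K$ implies (4) for $K$.

### Step 3. The lower bound

Steps 3 and 4 follow the moment arguments of [SS]. Consider the random measures
$$\nu_R(dt)=\alpha_1(2R)^{-1}f_{2R}(\omega_t)\,dt\qquad\text{on }[0,1].$$
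Each has expected mass 1. By stationarity and (4), the expectations of the energies $\iint|t-s|^{-\gamma}\nu_R(dt)\nu_R(ds)$ are bounded in $R$. The squared mass is at most the energy.

The Paley–Zygmund and Markov inequalities give constants $p>0$ and $C'<\infty$ such that, with probability at least $p$, the measure $\nu_R$ has mass at least $1/2$ and energy at most $C'$. With probability at least $p$ this holds for infinitely many $R$. On that event, a subsequence converges weakly to a nonzero measure $\nu$ of finite energy.

The sets $E_R=\{t\in[0,1]:f_R(\omega_t)=1\}$ decrease in $R$, so $\nu$ is supported on $\bigcap_R\overline{E_R}$. Each $E_R$ is a finite union of intervals, so this intersection differs from $\bigcap_RE_R\subset\mathcal E$ by a countable set. A measure of finite energy has no atoms. Hence $\nu$ is carried by $\mathcal E$.

Frostman's criterion gives $\dim\mathcal E\ge\gamma$ with positive probability, and so almost surely by Step 1. Let $\gamma\uparrow1-\theta$.

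### Step 4. The upper bound

Let $I_x$ be the probability that $x$ is pivotal for $f_R$. We use the standard estimate
$$\sum_xI_x\le C\,\alpha_1(R)\Lambda(R),\tag{5}$$
and recall its derivation from (P1).

A pivotal bit at distance $r\le R/2$ from the origin has four alternating arms to distance $cr$. There is also an open arm from the origin to distance $r/2$, and one from distance $2r$ to $R$. Thus $I_x\le C\alpha_1(R)\alpha_4(r)$. These bits contribute at most
$$C\alpha_1(R)\sum_{1\le r\le R}\Lambda(r)/r\le C\alpha_1(R)\Lambda(R).$$

Now take a pivotal bit beyond distance $R/2$, and let $k$ be one plus its distance from the boundary. It has four alternating arms to distance $ck$. Since the ball is convex, it also has three alternating arms in a half-plane from scale $Ck$ to scale $cR$. In addition, the origin is connected to distance $R/4$. Hence
$$I_x\le C\alpha_1(R)\alpha_4(k)(k/R)^2\le C\alpha_1(R)\alpha_4(R).$$
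There are at most $CR^2$ such bits, which proves (5).

If exchanging $x$ and $y$ changes $f_R$, then one of the two successive single-bit flips changes it. The expected number of changes of $f_R(\omega_t)$ per unit time is therefore at most
$$\sum_{x,y}K(x,y)(I_x+I_y)=2\sum_xI_x.$$
Divide $[0,1]$ into $\lceil\Lambda(R)\rceil$ equal intervals. If an interval meets $E_R$, then either $f_R=1$ at its left endpoint or $f_R$ changes within it. By (5), this has probability at most $C\alpha_1(R)$.

Fix $s>1-\theta$. The expected sum of the $s$-th powers of the lengths of the intervals meeting $E_R$ is at most $C\alpha_1(R)\Lambda(R)^{1-s}$. By the definition of $\theta$, this tends to zero along a sequence of radii. Fatou's lemma shows that $\bigcap_RE_R$ almost surely has zero $s$-dimensional Hausdorff measure.

The same argument applies to every vertex and every unit time interval. Taking a countable union and letting $s\downarrow1-\theta$ gives $\dim\mathcal E\le1-\theta$. ∎
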